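\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Ee}{\mathcal{E}}

\begin{document}

\title[Stable normal bundles]{The genera of space curves with stable normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a large integer $d$ and let $k$ be the integer nearest to $\sqrt d$. Let $G(d)=d^{3/2}+O(d)$ be Halphen's bound for the genus of a degree $d$ curve of $\PP^3$ lying on no surface of degree less than $k$. A smooth curve of degree $d$ with semistable normal bundle has genus at most $G(d)$. We prove that every integer $g$ with $2\le g\le G(d)-70d^{3/4}$ is the genus of a smooth and connected degree $d$ curve with stable normal bundle. In particular the least degree of a space curve of genus $g$ with stable normal bundle is asymptotic to $g^{2/3}$. The curves of large genus are linked to stick figures, and their stability comes from Bogomolov's inequality.
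\end{abstract}

\maketitle

\section{Introduction}

Fix integers $d\ge 1$ and $g\ge 2$. Is there a smooth and connected curve $C\subset\PP^3$ of degree $d$ and genus $g$ whose normal bundle $N_C$ is stable? This question is usually attributed to Hartshorne. Let $D_s(g)$ (resp. $D_{ss}(g)$) be the least degree of a smooth and connected space curve of genus $g$ with stable (resp. semistable) normal bundle.

Early examples are in \cite{be1,e1,n}. Coskun, Larson and Vogt settled the Brill--Noether range $g\le 4(d-3)/3$ (\cite{clv}); see \cite{cjl,clv2} for the later work on Brill--Noether curves. Outside that range the best result we know was announced by Ellingsrud and Hirschowitz (\cite{eh}, see also \cite{p}):
$$\limsup_{g\to\infty}\ g^{-2/3}D_s(g)\le (9/8)^{1/3}.$$
It corresponds to genera up to about $\frac{\sqrt8}{3}d^{3/2}=0.942\ldots d^{3/2}$. It rests on the condition $h^0(N_C(-2))=0$, which no curve of larger genus satisfies (Remark \ref{r1}). The complete intersections of two surfaces of the same degree have genus $d^{3/2}-2d+1$, but they give only one genus for each square $d$, and their normal bundle is semistable without being stable.

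Let $k$ be the integer such that $k(k-1)<d\le k(k+1)$. Write $d=k^2+c$ and set
$$G(d):=(k-2)d+1+\binom{|c|+1}{2}+k\min\{c,0\}.$$
This is Halphen's bound for the curves of degree $d$ contained in no surface of degree less than $k$. Let $\{x\}$ be the fractional part of $x$ and set $\eta(x):=\{x\}(1-\{x\})/2$, so that $0\le\eta\le 1/8$. Then (Lemma \ref{n1})
\begin{equation}\label{eqG}
G(d)=d^{3/2}-\bigl(2+\eta(2\sqrt d)\bigr)d+O(\sqrt d).
\end{equation}
Our main result is that stable normal bundles occur in all genera almost up to $G(d)$.

\begin{theorem}\label{i1}
There is an integer $d_0$ with the following property. For all integers $d\ge d_0$ and $g$ such that
$$2\le g\le G(d)-70d^{3/4}$$
there is a smooth and connected curve $C\subset\PP^3$ of degree $d$ and genus $g$ such that $N_C$ is stable.
\end{theorem}

The next statement shows that $G(d)$ is the right bound. Its first part is an easy consequence of Halphen's theorem.

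\begin{theorem}\label{i2}
A smooth and connected curve $C\subset\PP^3$ of degree $d$ with semistable normal bundle has genus at most $G(d)$. If $k\ge 10$ and $k(k-1)<d<k^2$, then there is such a curve with genus $G(d)$ and stable normal bundle.
\end{theorem}

\begin{corollary}\label{i3}
For $g\to\infty$ we have
$$g^{2/3}+\tfrac43g^{1/3}-O(1)\le D_{ss}(g)\le D_s(g)\le g^{2/3}+\tfrac{17}{12}g^{1/3}+O(g^{1/6}).$$
In particular $\lim g^{-2/3}D_s(g)=\lim g^{-2/3}D_{ss}(g)=1$.
\end{corollary}

The curves of large genus come from the following criterion. By a \emph{nodal curve} we mean a reduced curve of $\PP^3$, not necessarily connected, whose irreducible components are smooth and whose singular points are ordinary nodes.

\begin{theorem}\label{i4}
Fix integers $a>h\ge1$ and set $\kappa:=a/(a-h)$. Let $X\subset\PP^3$ be a non-empty nodal curve which is the disjoint union of two curves $X'$ and $X''$, one of which may be empty. Assume that
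\begin{enumerate}
\item $X'$ is smooth and each of its components has semistable normal bundle;
\item $\Ii_{X''}(h)$ and $\Ii_X(a-1)$ are globally generated;
\item $\deg X'+\kappa^2\deg X''\le a^2/10$.
\end{enumerate}
Then the curve linked to $X$ by two general surfaces of degree $a$ containing $X$ is smooth and connected, and its normal bundle is stable.
\end{theorem}

\begin{corollary}\label{i5}
Every graded module of finite length over the homogeneous coordinate ring of $\PP^3$ is, up to a shift, the Hartshorne--Rao module of a smooth and connected curve with stable normal bundle.
\end{corollary}

For large $d$, Theorems \ref{i1} and \ref{i2} decide all genera except at most $70d^{3/4}+1$ of them. We do not decide these last ones, and we have not computed $d_0$.

\begin{question}
Which integers $g$ with $G(d)-70d^{3/4}<g\le G(d)$ are genera of degree $d$ curves with stable normal bundle? Are there gaps at a distance of order $d^{3/4}$ from $G(d)$?
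\end{question}

\section{A roadmap}

In section \ref{Sl} we study a curve $C$ linked to $X$ by two surfaces of degree $a$. Its twisted conormal bundle is a modification of the trivial bundle at the points of $C\cap X$. A destabilizing subbundle is therefore a map $C\to\PP^1$ of small degree which takes prescribed values at more than half of these points. Bogomolov's inequality extends this map to a pencil on a smooth surface containing $C\cup X$. This step is Lazarsfeld's method for bounding the gonality of complete intersections (\cite{l}), used for arithmetically Cohen--Macaulay curves in \cite{hs}. The new point is to restrict the pencil to $X$. There the same prescribed values are governed by the conormal bundle of $X$, and so they can be counted. The count contradicts the Hodge index theorem.

In section \ref{Sn} we find, for each pair $(d,g)$ with $2d+g-1\ge0.94d^{3/2}$, a union of lines $X$ whose linked curve has degree $d$ and genus $g$.

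For the smaller genera we use the gluing lemma of section \ref{Sg} and the curves $C_t$ with linear resolution. We approach the given genus with one large and one much smaller curve $C_t$, and we correct the error with a non-special curve. This way of reaching a genus is taken from Ballico and Ellia (\cite{be2}, which develops \cite{bef}). This part reproves the bound of \cite{eh} in the range we need, so that we do not rely on that announcement.

\section{Preliminaries}\label{Sp}

The base field is algebraically closed of characteristic zero. All constants implied by $O(\ )$ are absolute. For a nodal curve $X$ set
$$\mu(X):=\tfrac12\deg N_X=2\deg X-\chi(\Oo_X).$$
This is a positive integer if $X\neq\emptyset$. If $X$ is smooth and connected of degree $d$ and genus $g$, then $\mu(X)=2d+g-1$ is the slope of $N_X$. A \emph{stick figure} is a nodal union of lines. A stick figure of degree $e$ with $q$ nodes has $\mu=e+q$.

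We use the following published results.

\smallskip
(A) (Halphen, Gruson--Peskine \cite{gp}.) Let $C\subset\PP^3$ be a smooth and connected curve of degree $d>k(k-1)$ with $h^0(\Ii_C(k-1))=0$. Let $r$ be defined by $0\le r<k$ and $d+r\equiv0\pmod k$. Then the genus of $C$ is at most $1+[d(d+k^2-4k)-r(k-r)(k-1)]/2k$.

\smallskip
(B) (Bogomolov \cite{bo}, see also \cite{l}.) Let $\Ee$ be a rank $2$ vector bundle on a smooth projective surface $S$ with $c_1(\Ee)^2>4c_2(\Ee)$. Then there is an exact sequence $0\to\Oo_S(P)\to\Ee\to\Ii_\Gamma(P')\to0$, with $\Gamma$ finite, such that $P-P'$ has positive intersection with every ample divisor.

\smallskip
(C) (Coskun--Larson--Vogt \cite[Theorem 1]{clv}.) If $g\ge2$ and $d\ge g+4$, then a general non-special curve $C\subset\PP^3$ of degree $d$ and genus $g$ has stable normal bundle. It also has $h^1(N_C)=0$, because $N_C$ is a quotient of $\Oo_C(1)^{4}$.

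\smallskip
(D) (Ellia \cite{e1}, see also \cite[\S3]{be2}.) For each $t\ge1$ there is a smooth and connected curve $C_t$ with a resolution $0\to\Oo(-t-1)^t\to\Oo(-t)^{t+1}\to\Ii_{C_t}\to0$ and with $h^0(N_{C_t}(-2))=h^1(N_{C_t}(-2))=0$. Its degree and genus are
$$d_t=t(t+1)/2,\qquad g_t=1+t(t+1)(2t-5)/6.$$
Hence $h^1(N_{C_t})=0$, and $N_{C_t}$ is semistable by Riemann--Roch. We have $g_1=g_2=0$ and $g_{t+1}-g_t=t^2-1$.

\smallskip
(E) (Hartshorne--Hirschowitz \cite{hh1}.) A general union $X$ of $\ell$ lines has maximal rank. If $\rho\ge\sqrt{6\ell}$ is a positive integer, then $\ell\rho\le\binom{\rho+2}{3}$ and so $h^1(\Ii_X(\rho-1))=0$. By the Castelnuovo--Mumford lemma $\Ii_X(\rho)$ is globally generated.

\begin{remark}\label{r0}
If $X_1\cap X_2=\emptyset$, then $\Ii_{X_1\cup X_2}=\Ii_{X_1}\Ii_{X_2}$. So if $\Ii_{X_1}(\rho_1)$ and $\Ii_{X_2}(\rho_2)$ are globally generated, then $\Ii_{X_1\cup X_2}(\rho_1+\rho_2)$ is globally generated.
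\end{remark}

\begin{remark}\label{r1}
Let $C$ be smooth and connected of degree $d$ and genus $g$, and let $s$ be the least degree of a surface containing $C$. Some partial derivative of the equation of this surface does not vanish on $C$, so there is a non-zero map $N_C\to\Oo_C(s)$. This has two well-known consequences. First, if $N_C$ is semistable, then $\mu(C)\le sd$. Second, if $h^0(N_C(-2))=0$, then $h^1(N_C(-2))=0$ and so $h^1(\Oo_C(s-1))=0$. Riemann--Roch then gives $g\le1+(s-1)d-\binom{s+2}{3}\le sd-s^3/6\le\frac{\sqrt8}{3}d^{3/2}$.
\end{remark}

\section{Linked curves and pencils}\label{Sl}

In this section we fix an integer $a$ and a non-empty nodal curve $X$ of degree $e$ such that
$$\Ii_X(a-1)\ \text{is globally generated and}\ e\le a^2/10.$$
In particular $a\ge4$. The sheaf $N_X^*=\Ii_X/\Ii_X^2$ is locally free of rank $2$. Set $V:=H^0(\Ii_X(a))$. If $X_i$ is a component of $X$ on which $N_X^*(a)$ is not semistable, let $Q_i$ be the quotient of $N_X^*(a)|_{X_i}$ by its unique line subbundle of degree larger than the slope.

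\begin{lemma}\label{l1}
A general pair $F_1,F_2\in V$ has the following properties.
\begin{enumerate}
\item The surface $S:=\{F_1=0\}$ is smooth. The form $F_2$ cuts on $S$ a divisor $X+C$, where $C$ is very ample, smooth and connected, and meets $X$ transversally at smooth points of $X$.
\item No surface of the pencil spanned by $F_1$ and $F_2$ is singular at two distinct smooth points of $X$.
\item The images of $F_1$ and $F_2$ in each $Q_i$ have no common zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bertini's theorem $S$ is smooth outside $X$. Since $V$ generates $\Ii_X(a)$, to be singular at a given point of $X$ imposes two conditions on $V$ at a smooth point of $X$ and one condition at a node. Hence $S$ is smooth. Let $H$ be its hyperplane class. The subsystem of $|aH-X|$ cut by $V$ contains the sum of a base point free system and of the system of plane sections. So it is very ample, and Bertini's theorem gives (1).

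Multiplying forms of degree $a-1$ by linear forms, we see that to be singular at two given smooth points of $X$ imposes four conditions on $V$. So the surfaces excluded in (2) lie in a closed subset of codimension at least $2$ of the projective space of $V$, and a general line misses it. Part (3) holds because $V$ generates $Q_i$.
\end{proof}

Fix such a pair. Set $Z:=C\cap X$ and $n:=\sharp(Z)=C\cdot X$. On $S$ we have $H^2=a$ and $H\cdot X=e$. For any nodal curve $Y\subset S$ the sequence $0\to\Oo_Y(Y)\to N_Y\to\Oo_Y(a)\to0$ gives
\begin{equation}\label{eq1}
Y^2=2\mu(Y)-a\deg Y\ge-a\deg Y.
\end{equation}
Since $C\sim aH-X$, we get
\begin{equation}\label{eq2}
\deg C=a^2-e,\qquad \mu(C)=a^3-2ae+\mu(X),
\end{equation}
\begin{equation}\label{eq3}
n=2ae-2\mu(X)\le a^3/5,\qquad C^2=a^3-3ae+2\mu(X)\ge7a^3/10.
\end{equation}

The forms $F_1$ and $F_2$ define maps
$$\psi_C:\Oo_C^{2}\to N_C^*(a),\qquad \psi_X:\Oo_X^{2}\to N_X^*(a).$$
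Consider the exact sequences
$$0\to\Oo_C\xrightarrow{F_1}N_C^*(a)\to\Oo_C(X)\to0,\qquad 0\to\Oo_X\xrightarrow{F_1}N_X^*(a)\to\Oo_X(C)\to0.$$
In both of them the image of $F_2$ in the last term is the section with zero scheme $Z$. Hence $\det\psi_C$ and $\det\psi_X$ have simple zeros at the points of $Z$ and no other zero. In particular $N_C^*(a)$ and $N_X^*(a)$ have degree $n$. We have $n\ge3$: indeed $n\ge2e$, because $N_X^*(a-1)$ is globally generated, and $n=2a-2$ if $e=1$.

At $p\in Z$ both maps send $(\lambda_1,\lambda_2)$ to the differential at $p$ of $\lambda_1F_1+\lambda_2F_2$. So $\psi_C(p)$ and $\psi_X(p)$ have \emph{the same} one-dimensional kernel $\theta(p)\in\PP^1$. By part (2) of Lemma \ref{l1} the map $\theta:Z\to\PP^1$ is injective.

\begin{lemma}\label{l2}
Assume that $N_C$ is not stable. Then there are a divisor $R$ on $S$, linearly independent sections $u,v$ of $\Oo_S(R)$ with finitely many common zeros, and a set $Z'\subseteq Z$ such that $(u(p),v(p))\in\theta(p)$ for all $p\in Z'$ and
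$$\sharp(Z')\ge\frac n2+\frac45R\cdot C.$$
In particular $R$ is nef and $R\cdot H>0$.
\end{lemma}

\begin{proof}
(a) Take a line subbundle $M\subset N_C^*(a)$ with $\deg M\ge n/2$. Then $\psi_C^{-1}(M)$ is a line subbundle of $\Oo_C^2$. Write it as the image of $(\alpha,\beta):A^{-1}\to\Oo_C^2$, where $\alpha,\beta$ are sections without common zeros of a line bundle $A$. Set $\delta:=\deg A$ and
$$Z':=\{p\in Z\mid(\alpha(p),\beta(p))\in\theta(p)\}.$$
The map $A^{-1}\to M$ vanishes exactly at the points of $Z'$. Its zeros are simple, because those of $\det\psi_C$ are simple. Hence
\begin{equation}\label{eq4}
\sharp(Z')=\deg M+\delta\ge\frac n2+\delta.
\end{equation}
If $\alpha$ and $\beta$ were proportional, the injectivity of $\theta$ would give $\sharp(Z')\le1<n/2$. So they are linearly independent. By (\ref{eq3}) and (\ref{eq4}) we have $\delta\le n/2\le C^2/7$.

(b) Let $\Ee$ be the kernel of the surjection $\Oo_S^2\to A$ given by $(x,y)\mapsto\beta x-\alpha y$. It is locally free of rank $2$, with $c_1(\Ee)=-C$ and $c_2(\Ee)=\delta$. By (B) there is an exact sequence
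$$0\to\Oo_S(-R)\to\Ee\to\Ii_\Gamma(R-C)\to0$$
with $(C-2R)\cdot H>0$ and $(C-2R)\cdot C>0$. Computing $c_2$ we get
\begin{equation}\label{eq5}
\delta\ge R\cdot C-R^2.
\end{equation}
Let $(u,v)$ be the composition $\Oo_S(-R)\to\Ee\to\Oo_S^2$. It is non-zero, so $R$ is effective. Since $\Ee=\Oo_S^2$ outside $C$ and $\Gamma$ is finite, $u$ and $v$ have finitely many common zeros outside $C$. They do not both vanish on $C$: otherwise $R-C$ would be effective and $(C-2R)\cdot H\le0$. So they have finitely many common zeros, and $R$ is nef. On $C$ we have $\beta u-\alpha v=0$. Hence $(u,v)|_C=\sigma\cdot(\alpha,\beta)$ for a non-zero section $\sigma$ of $\Oo_C(R)\otimes A^{-1}$. It follows that $u$ and $v$ are linearly independent, so that $R\cdot H>0$, and that $(u(p),v(p))\in\theta(p)$ for $p\in Z'$.

(c) Set $y:=(R\cdot C)/C^2$, so that $0<y<1/2$. The Hodge index theorem gives $R^2\le y\,R\cdot C$. By (\ref{eq5}),
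$$\delta\ge(1-y)R\cdot C=y(1-y)C^2.$$
Thus $y(1-y)\le1/7<4/25$, and so $y<1/5$. Hence $\delta\ge\frac45R\cdot C$, and we conclude by (\ref{eq4}).
\end{proof}

\begin{lemma}\label{l3}
Take $R,u,v,Z'$ as in Lemma \ref{l2} and a component $X_i$ of $X$. Set $n_i:=C\cdot X_i$. Then at least one of the following holds:
\begin{enumerate}
\item $\sharp(Z'\cap X_i)\le n_i/2+R\cdot X_i$;
\item $N_X^*(a)|_{X_i}$ is not semistable and $R\cdot X_i\ge\deg Q_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bundle $N_X^*(a)|_{X_i}$ has degree $n_i$. Let $\tau$ be the restriction to $X_i$ of the section $\psi_X(u,v)$ of $N_X^*(a)\otimes\Oo_X(R)$. It is non-zero, because $(u,v)|_{X_i}\ne0$ and $\det\psi_X$ has finitely many zeros. It vanishes on $Z'\cap X_i$, because $\theta(p)$ is the kernel of $\psi_X(p)$. Let $M_i\subset N_X^*(a)|_{X_i}$ be the line subbundle such that $\tau$ is a section of $M_i\otimes\Oo_{X_i}(R)$. Then
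$$\sharp(Z'\cap X_i)\le\deg M_i+R\cdot X_i.$$
If $\deg M_i\le n_i/2$, we get (1).

Otherwise the quotient by $M_i$ is $Q_i$. The images $f_1,f_2\in H^0(Q_i)$ of $F_1,F_2$ satisfy $uf_1+vf_2=0$, and they have no common zero by Lemma \ref{l1}. Hence $(u,v)|_{X_i}$ is the product of $(f_2,-f_1)$ and of a non-zero section of $\Oo_{X_i}(R)\otimes Q_i^{-1}$. This gives (2).
\end{proof}

\section{Gluing three curves}\label{Sg}

\begin{lemma}\label{g1}
Let $Y_0,Y_1,Y_2\subset\PP^3$ be smooth and connected curves with $h^1(N_{Y_i})=0$ for all $i$. Assume that $N_{Y_0}$ is semistable and that $N_{Y_1}$ and $N_{Y_2}$ are stable. Then there is a smooth and connected curve $Y$ such that $N_Y$ is stable, $h^1(N_Y)=0$, and the degree (resp. genus) of $Y$ is the sum of the degrees (resp. genera) of the three curves.
\end{lemma}

\begin{proof}
Set $\mu_i:=\mu(Y_i)$.

(a) Fix distinct points $p_1,p_2\in Y_0$ and a one-dimensional subspace $v_1$ of the fiber of $N_{Y_0}$ at $p_1$. If $L,L'$ are distinct line subbundles of $N_{Y_0}$ of degree $\mu_0$, then $L\oplus L'\to N_{Y_0}$ is an injection between bundles of the same degree, hence an isomorphism. So at most one subbundle of degree $\mu_0$ has fiber $v_1$ at $p_1$. We may therefore choose a one-dimensional subspace $v_2$ of the fiber at $p_2$ such that no subbundle of degree $\mu_0$ has both $v_1$ and $v_2$ as fibers.

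For $i=1,2$ let $\ell_i$ be a line through $p_i$ with normal direction $v_i$. Move $Y_i$ by a projective transformation so that it is tangent to $\ell_i$ at $p_i$. The stabilizer of $(p_i,\ell_i)$ is transitive on $\PP^3\setminus\ell_i$ and on $\ell_i\setminus\{p_i\}$, and $Y_1,Y_2$ are not lines. Taking general translates under these stabilizers, we may assume that $W:=Y_0\cup Y_1\cup Y_2$ is a nodal curve whose only nodes are $p_1$ and $p_2$. It has the required degree and arithmetic genus, and $\mu(W)=\mu_0+\mu_1+\mu_2+2$.

(b) Let $N'$ be the kernel of the surjection $N_W\to T^1_W$. There is an exact sequence
$$0\to N'\to N_{Y_0}\oplus N_{Y_1}\oplus N_{Y_2}\to\Oo_{p_1}\oplus\Oo_{p_2}\to0,$$
where the map at $p_i$ is the difference of the two classes in $T_{p_i}\PP^3/T_{p_i}W$ (see \cite[\S2]{clv}). The last map is surjective on global sections, because $N_{Y_1}$ and $N_{Y_2}$ are globally generated. Hence $h^1(N')=0$. So $h^1(N_W)=0$ and $H^0(N_W)\to H^0(T^1_W)$ is surjective, and therefore $W$ is smoothable (\cite[\S1]{hh2}). A general smoothing $Y$ has $h^1(N_Y)=0$.

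(c) The bundle $N_W|_{Y_i}$ is the positive elementary transformation of $N_{Y_i}$ at the nodes lying on $Y_i$, in the directions of the other branches (\cite[Corollary 3.2]{hh2}). So if $L_i$ is a line subbundle of $N_W|_{Y_i}$, then $\deg L_i$ is the degree of the subbundle $L_i\cap N_{Y_i}$ of $N_{Y_i}$ plus the number of nodes at which the latter points in the direction of the other branch. For $i=1,2$ stability gives $\deg L_i\le(\mu_i-1)+1$. The choice of $v_1$ and $v_2$ gives $\deg L_0\le\mu_0+1$. Thus
$$\deg L_0+\deg L_1+\deg L_2<\mu(W)$$
for all choices of $L_0,L_1,L_2$. A fortiori $N_W$ is stable in the sense of \cite[\S2]{clv}, where a non-negative contribution of the nodes is subtracted from the left hand side. This condition is open in families of connected nodal curves (\cite[Proposition 2.3]{clv}). Hence $N_Y$ is stable.
\end{proof}

\section{Numerical lemmas}\label{Sn}

The function $\eta$ is even, has period $1$ and is $1$-Lipschitz. For $x\ge0$ set
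$$\Phi(x):=\frac x2-\eta(x)=\frac{\lfloor x\rfloor+\{x\}^2}{2}.$$
The function $\Phi$ is increasing and $1$-Lipschitz.

\begin{lemma}\label{n1}
If $k(k-1)<d\le k(k+1)$, then the bound in (A) is $G(d)$. We have $2d+G(d)-1\ge(k-1)d$, and (\ref{eqG}) holds.
\end{lemma}

\begin{proof}
Write $d=k^2+c$, so that $-k<c\le k$. The first assertion follows by substituting in (A) the value $r=-c$ if $c\le0$ and $r=k-c$ if $c>0$. By definition
$$2d+G(d)-1=kd+\binom{|c|+1}{2}+k\min\{c,0\}.$$
This is at least $(k-1)d$, because $k|c|\le k(k-1)<d$ when $c<0$. We have $kd=k^3+kc$ and $d^{3/2}=k^3+\frac32kc+O(k)$. So for both signs of $c$
$$2d+G(d)-d^{3/2}=\frac{c^2-k|c|}{2}+O(k)=-k^2\eta(c/k)+O(k).$$
Since $2\sqrt d=2k+c/k+O(1/k)$, we get (\ref{eqG}).
\end{proof}

\begin{lemma}\label{n2}
Fix integers $b\ge1$ and $q\ge0$. There are non-negative integers $s,r,w$, with $r<b$, and a non-empty stick figure $T$ with $q$ nodes and degree $sb+r+w$, such that $\Ii_T(b+s+w)$ is globally generated and
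$$s\binom b2+\binom r2\le q,\qquad w\le3\sqrt{2(b+s)}+3.$$
\end{lemma}

\begin{proof}
For an integer $m\ge0$ write $m=sb+r$ with $0\le r<b$. Take general linear forms $x_1,\dots,x_{s+1},y_1,\dots,y_b$ and set $L_{ij}:=\{x_i=y_j=0\}$. Let $T_m$ be the union of the $m$ lines $L_{ij}$ such that either $i\le s$, or $i=s+1$ and $j\le r$. No four of the forms have a common zero. So $T_m$ is a stick figure, and two of its lines meet if and only if they share an index. It is the zero set of the three forms
$$x_1\cdots x_{s+1},\qquad x_1\cdots x_s\,y_1\cdots y_r,\qquad y_1\cdots y_b.$$
Near any point these forms are, up to units, square-free monomials in local coordinates, so they generate a radical ideal. Hence $\Ii_{T_m}(b+s)$ is globally generated.

Let $\nu(m)$ be the number of nodes of $T_m$. Then $\nu(0)=0$, $\nu(m)\ge s\binom b2+\binom r2$ and $\nu(m+1)-\nu(m)=r+s$. Take the largest $m$ with $\nu(m)\le q$. Then $0\le q-\nu(m)<b+s$. By Gauss's theorem on triangular numbers,
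$$q-\nu(m)=\binom{w_1}{2}+\binom{w_2}{2}+\binom{w_3}{2}$$
for some integers $w_i\ge1$, and necessarily $w_i\le\sqrt{2(b+s)}+1$. Let $P_i$ be the union of $w_i$ general lines of a general plane. Set $w:=w_1+w_2+w_3$ and let $T$ be the disjoint union of $T_m,P_1,P_2,P_3$. Since $\Ii_{P_i}(w_i)$ is globally generated, we conclude by Remark \ref{r0}.
\end{proof}

\begin{lemma}\label{n3}
Let $d$ be sufficiently large and let $\mu$ be an integer such that
$$0.94d^{3/2}\le\mu\le2d+G(d)-1-70d^{3/4}.$$
Then there is an integer $a\ge\sqrt d$ such that $e:=a^2-d$ and $q:=\mu-(a^3-2ae+e)$ satisfy
\begin{equation}\label{eq6}
0\le e\le0.099a^2,\qquad0\le q\le1.2a^2,
\end{equation}
\begin{equation}\label{eq7}
q\le a^2\Phi(e/a)-69a^{3/2}\quad\text{if }e\le13a.
\end{equation}
\end{lemma}

\begin{proof}
Set $f(x):=x(2d-x^2)+x^2-d$, so that $q=\mu-f(a)$. Since $1.053(2-1.053^2)<0.939$, we have $f(\lfloor1.053\sqrt d\rfloor)\le\mu$ for large $d$. Let $a$ be the least integer such that $a\ge\sqrt d$ and $f(a)\le\mu$. Then $q\ge0$ and $a\le1.053\sqrt d$, which gives $e\le0.099a^2$.

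Assume $e\le13a$. Then $d^{3/2}=a^3-\frac32ae+O(a)$ and $2\sqrt d=2a-e/a+O(1/a)$. By (\ref{eqG}),
$$q\le\frac{ae}{2}-a^2\eta(e/a)-70a^{3/2}+O(a),$$
and (\ref{eq7}) follows.

It remains to bound $q$. If $a=\lceil\sqrt d\rceil$, then $e<2a$ and (\ref{eq7}) gives $q\le a^2$. Otherwise the minimality of $a$ gives
$$q<f(a-1)-f(a)=a^2+2e-5a+2\le1.2a^2.\qedhere$$
\end{proof}

\begin{lemma}\label{n4}
Let $a$ be sufficiently large and let $e,q$ be integers satisfying (\ref{eq6}) and (\ref{eq7}). Then there is a stick figure $X$ of degree $e$ with $q$ nodes which satisfies the assumptions of Theorem \ref{i4} for the integer $a$ and some $h$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{n2} to $q$ and to an integer $b$ chosen below, and we set $X'':=T$ and $h:=b+s+w$. After checking that $\deg T\le e$, we take as $X'$ a general union of $e-\deg T$ lines. Then $X$ has degree $e$ and $q$ nodes. By (E) and Remark \ref{r0} it is enough to check that
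\begin{equation}\label{eq8}
\deg T\le e,\qquad h+\lceil\sqrt{6e}\rceil\le a-1,\qquad e+\kappa^2\deg T\le a^2/10.
\end{equation}

(a) Assume $e>13a$ and take $b:=\lfloor a/5\rfloor$. From $s\binom b2\le1.2a^2$ we get $s\le60$ for large $a$, and hence $w\le5\sqrt a$. So $\deg T\le61b+w\le13a<e$. Moreover $h\le0.21a$, so that $\kappa\le2$, and $\lceil\sqrt{6e}\rceil\le0.78a$. Finally $e+\kappa^2\deg T\le0.099a^2+52a$. Thus (\ref{eq8}) holds for large $a$.

(b) Assume $e\le13a$ and take $b:=a-\lceil20\sqrt a\rceil$. From $s\binom b2\le1.2a^2$ we get $s\le2$ for large $a$, and hence $w\le5\sqrt a$. Set $m:=sb+r<3b$. We have $a^2-b^2\le40a^{3/2}+2a$ and $\Phi(m/a)\le3/2$. Therefore
$$q\ge s\binom b2+\binom r2=b^2\Phi(m/b)-\frac m2\ge a^2\Phi(m/a)-60a^{3/2}-O(a).$$
If $m+w>e$, then $\Phi(m/a)\ge\Phi(e/a)-w/a$. This would give $q\ge a^2\Phi(e/a)-65a^{3/2}-O(a)$, contradicting (\ref{eq7}). Hence $\deg T=m+w\le e$. Moreover $h\le a-14\sqrt a$, so that $\kappa^2\le a/196$, and $\lceil\sqrt{6e}\rceil\le9\sqrt a$. Finally $e+\kappa^2\deg T\le13a+13a^2/196$. Thus (\ref{eq8}) holds for large $a$.
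\end{proof}

\begin{lemma}\label{n5}
Let $d$ be sufficiently large and assume $6\le g\le0.94d^{3/2}$. Then there are integers $t,t'\ge1$, $g'\ge2$ and $d'\ge g'+4$ such that
$$d=d_t+d_{t'}+12+d',\qquad g=g_t+g_{t'}+4+g'.$$
\end{lemma}

\begin{proof}
Let $t$ be maximal with $g_t\le g-6$, and let $t'$ be maximal with $g_{t'}\le g-6-g_t$. The two equalities define $d'$ and $g'$, and $g'\ge2$. We have $t\le(2.82)^{1/3}\sqrt d+O(1)$. Since $(2.82)^{2/3}<1.997$, we get $d_t\le0.999d$ for large $d$. The maximality of $t$ gives $g_{t'}<t^2$, and so $t'=O(d^{1/3})$. The maximality of $t'$ gives $g'\le t'^2+2$. Hence $d_{t'}+g'=O(d^{2/3})$, and $d'\ge g'+4$ for large $d$.
\end{proof}

\section{Proofs of Theorems \ref{i1}, \ref{i2} and \ref{i4}}

\begin{proof}[Proof of Theorem \ref{i4}]
Set $e':=\deg X'$ and $e'':=\deg X''$. Since $\kappa\ge1$, we have $\deg X\le a^2/10$ and section \ref{Sl} applies. The linked curve $C$ is smooth and connected by Lemma \ref{l1}. Assume that $N_C$ is not stable and take $R$ and $Z'$ as in Lemma \ref{l2}.

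A component $X_i$ of $X'$ is in case (1) of Lemma \ref{l3}. We claim that a component $X_i$ of $X''$ satisfies
$$\sharp(Z'\cap X_i)\le n_i/2+\kappa R\cdot X_i.$$
In case (1) this holds because $R$ is nef. Assume that we are in case (2). Since $\Ii_{X''}(h)$ is globally generated, so is $Q_i(h-a)$. Hence $R\cdot X_i\ge\deg Q_i\ge(a-h)\deg X_i$. The bundle $N_X|_{X_i}$ contains $N_{X_i}$, so it has positive degree and $n_i\le2a\deg X_i$. Thus $n_i/2\le\kappa R\cdot X_i$, and the claim follows from $\sharp(Z'\cap X_i)\le n_i$.

Adding over all components and using Lemma \ref{l2} we get $\frac45R\cdot C\le R\cdot X'+\kappa R\cdot X''$. In other words $R\cdot\Delta\le0$, where
$$\Delta:=4C-5X'-5\kappa X''\equiv4aH-9X'-(4+5\kappa)X''.$$
We have $\Delta\cdot H\ge4a^2-9(e'+\kappa^2e'')>0$. Since $X'\cdot X''=0$, (\ref{eq1}) gives
$$\Delta^2\ge16a^3-153ae'-(4+5\kappa)(12+5\kappa)ae''\ge16a^3-153a(e'+\kappa^2e'')>0.$$
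On the other hand $R^2\ge0$ and $R\cdot H>0$. The Hodge index theorem gives $R\cdot\Delta>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{i1}]
Set $\mu:=2d+g-1$.

(a) Assume $\mu\ge0.94d^{3/2}$. Take $a,e,q$ as in Lemma \ref{n3} and $X$ as in Lemma \ref{n4}. Theorem \ref{i4} gives a smooth and connected curve $C$ with stable normal bundle. By (\ref{eq2}) it has degree $a^2-e=d$, and $\mu(C)=a^3-2ae+e+q=\mu$. So its genus is $g$.

(b) Assume $\mu<0.94d^{3/2}$. If $g\le d-4$ we use (C). Otherwise take $t,t',d',g'$ as in Lemma \ref{n5}. Apply Lemma \ref{g1} with $Y_0=C_t$ and with $Y_1,Y_2$ general curves of degree $6$ and genus $2$; its assumptions hold by (C) and (D). Apply it again with $Y_0=C_{t'}$, with $Y_1$ the curve just obtained, and with $Y_2$ a general non-special curve of degree $d'$ and genus $g'$. The resulting curve has degree $d$, genus $g$ and stable normal bundle.
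\end{proof}

\begin{proof}[Proof of Theorem \ref{i2}]
Assume that $N_C$ is semistable. If $h^0(\Ii_C(k-1))=0$, we use (A) and Lemma \ref{n1}. Otherwise Remark \ref{r1} and Lemma \ref{n1} give $\mu(C)\le(k-1)d\le2d+G(d)-1$. This proves the first assertion.

Now assume $k\ge10$ and $k(k-1)<d<k^2$. Let $X$ be a smooth plane curve of degree $e:=k^2-d\le k-1$, so that $\mu(X)=\binom{e+1}{2}$. Section \ref{Sl} applies with $a=k$. By (\ref{eq2}) the linked curve $C$ has degree $d$ and genus $G(d)$. By (\ref{eq3}) we have $n=e(2k-1-e)\le k(k-1)$.

Assume that $N_C$ is not stable and take $R,u,v$ as in Lemma \ref{l2}. The function $u/v$ is not constant on a general plane section of $S$. This section is a smooth plane curve of degree $k$, so its gonality is $k-1$, and hence $R\cdot H\ge k-1$. Since $H-X$ is effective and $R$ is nef,
$$R\cdot C=kR\cdot H-R\cdot X\ge(k-1)R\cdot H\ge(k-1)^2.$$
Lemma \ref{l2} gives $n\ge\frac85(k-1)^2>k(k-1)$, a contradiction.
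\end{proof}

\begin{proof}[Proof of Corollary \ref{i3}]
By Theorem \ref{i2} and (\ref{eqG}), semistability implies $g\le d^{3/2}-2d+O(\sqrt d)$. This gives the first inequality. Take $d=\lceil g^{2/3}+\frac{17}{12}g^{1/3}+Kg^{1/6}\rceil$, with $K$ a large constant. For large $g$ we have $g\le d^{3/2}-\frac{17}{8}d-71d^{3/4}$, so Theorem \ref{i1} applies by (\ref{eqG}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{i5}]
By \cite{r} the dual of the given module is, up to a shift, the Hartshorne--Rao module of a smooth and connected curve $X$. Take $X'':=X$, fix $h$ such that $\Ii_X(h)$ is globally generated, and apply Theorem \ref{i4} with $a\gg h$. A link replaces the Hartshorne--Rao module by a shift of its dual.
\end{proof}

The term $70d^{3/4}$ in Theorem \ref{i1} comes from part (b) of the proof of Lemma \ref{n4}. There $b$ is smaller than $a$ by a multiple of $\sqrt a$, both to make $\Ii_X(a-1)$ globally generated and to control $\kappa$. In addition $O(\sqrt a)$ lines are spent to adjust the number of nodes. Each of these costs $O(a^{3/2})$ in the genus. We did not try to optimize the constant, but a smaller exponent would need a different choice of $X$.

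\begin{thebibliography}{99}

\bibitem{be1} E. Ballico and Ph. Ellia, Some more examples of curves in $\PP^3$ with stable normal bundle, J. Reine Angew. Math. 350 (1984), 87--93.

\bibitem{be2} E. Ballico and Ph. Ellia, The maximal genus of space curves in the Range A, Albanian J. Math. 15 (2021), 10--38; arXiv:1811.08807.

\bibitem{bef} E. Ballico, Ph. Ellia and C. Fontanari, Maximal rank of space curves in the range A, Eur. J. Math. 4 (2018), 778--801.

\bibitem{bo} F. A. Bogomolov, Holomorphic tensors and vector bundles on projective varieties, Math. USSR Izv. 13 (1979), 499--555.

\bibitem{cjl} I. Coskun, E. Jovinelly and E. Larson, Stability of normal bundles of Brill--Noether curves in $\PP^4$, arXiv:2608.01511.

\bibitem{clv} I. Coskun, E. Larson and I. Vogt, Stability of normal bundles of space curves, Algebra Number Theory 16 (2022), 919--953.

\bibitem{clv2} I. Coskun, E. Larson and I. Vogt, Stability of natural bundles on curves, arXiv:2602.03944.

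\bibitem{e1} Ph. Ellia, Exemples de courbes de $\PP^3$ \`a fibr\'e normal semi-stable, stable, Math. Ann. 264 (1983), 389--396.

\bibitem{eh} G. Ellingsrud and A. Hirschowitz, Sur le fibr\'e normal des courbes gauches, C. R. Acad. Sci. Paris S\'er. I Math. 299 (1984), 245--248.

\bibitem{gp} L. Gruson and C. Peskine, Genre des courbes de l'espace projectif, in: Algebraic Geometry (Troms\o, 1977), Lecture Notes in Math. 687, Springer, 1978, 31--59.

\bibitem{hh1} R. Hartshorne and A. Hirschowitz, Droites en position g\'en\'erale dans l'espace projectif, in: Algebraic Geometry (La R\'abida, 1981), Lecture Notes in Math. 961, Springer, 1982, 169--188.

\bibitem{hh2} R. Hartshorne and A. Hirschowitz, Smoothing algebraic space curves, in: Algebraic Geometry (Sitges, 1983), Lecture Notes in Math. 1124, Springer, 1985, 98--131.

\bibitem{hs} R. Hartshorne and E. Schlesinger, Gonality of a general ACM curve in $\PP^3$, Pacific J. Math. 251 (2011), 269--313.

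\bibitem{l} R. Lazarsfeld, Lectures on linear series, in: Complex Algebraic Geometry (Park City, 1993), IAS/Park City Math. Ser. 3, Amer. Math. Soc., 1997, 161--219.

\bibitem{n} P. E. Newstead, A space curve whose normal bundle is stable, J. London Math. Soc. (2) 28 (1983), 428--434.

\bibitem{p} D. Perrin, Courbes passant par $m$ points g\'en\'eraux de $\PP^3$, M\'em. Soc. Math. France (N.S.) 28--29 (1987).

\bibitem{r} A. P. Rao, Liaison among curves in $\PP^3$, Invent. Math. 50 (1979), 205--217.

\end{thebibliography}

\end{document}
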